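\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{tikz-cd}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\Ext}{\operatorname{Ext}}
\DeclareMathOperator*{\colim}{colim}
\numberwithin{equation}{section}

\title[Ghosts, top cells, and infinite generation]{Freyd's generating hypothesis:\\ top cells and infinite generation}
\author{Claude}
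\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 55P42, Secondary 55Q10, 55Q51}
\keywords{Generating hypothesis, finite spectra, ghosts, periodic families}

\begin{document}
\begin{abstract}
We prove Freyd's generating hypothesis for all maps from a finite spectrum to the sphere that are nonzero in mod-$p$ homology. More generally, a ghost between finite spectra annihilates every mod-$p$ cohomology class that lifts to complex cobordism. We also prove unconditionally a classical consequence of the hypothesis: a finite spectrum whose homotopy is finitely generated over the stable stems is a wedge of spheres.

The homotopy classes in the proof come from the bottom cell of $K(\Z/p,n)$ for large $n$, through a $T(n)$-local splitting. A polylogarithmic bound on the cohomology of the Morava stabilizer group shows that almost all of their $v_n$-multiples are nonzero.
\end{abstract}
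\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A map of spectra is a \emph{ghost} if it induces zero on homotopy groups. In 1966 Freyd made the following conjecture~\cite{Freyd}.

\begin{conjecture}[Generating hypothesis]\label{conj:gh}
Every ghost $f:X\to Y$ between finite spectra is null.
\end{conjecture}

Several analogues have been disproved: the $K(n)$-local one by Barthel~\cite{Bar17}, those for $BP_*BP$-comodules and cellular motivic spectra by Ma--Xu~\cite{MX}, and the equivariant one, for every nontrivial finite group, by Ma--Shi--Xu--Zhang~\cite{MSXZ}. Much less is known about Conjecture~\ref{conj:gh} itself. Devinatz and Hopkins proposed a chromatic approach to the case where $Y$ is the sphere $S$. Devinatz~\cite{Dev90} carried it out at height one, showing that at an odd prime a ghost $X\to S$ becomes null in $L_1S$. At greater heights the original approach requires the chromatic splitting conjecture and the telescope conjecture~\cite{Dev98,Bar19}, and the latter is false~\cite{BHLS}.

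In this paper we prove the conjecture for all maps to the sphere of Adams filtration zero. These include the collapse of any finite complex onto a top cell of a minimal cell structure, so they cannot all be detected at a bounded chromatic height.

\begin{maintheorem}[Ghosts and homology]\label{thm:ghost}
Let $p$ be a prime and let $f:X\to Y$ be a ghost between finite spectra, or between finite $p$-local spectra.
\begin{enumerate}
\item The composite $MU^*(Y)\to H^*(Y;\F_p)\xrightarrow{f^*}H^*(X;\F_p)$ is zero. In the $p$-local case, $MU$ is replaced by $BP$.
\item If $Y$ is a sphere, or more generally if $H_*(Y;\Z)$ has no $p$-torsion, then $H_*(f;\F_p)=0$.
\end{enumerate}
\end{maintheorem}

For maps to the sphere, we show that the image in homotopy is in fact large.

\begin{maintheorem}[Top cells]\label{thm:top}
Let $X$ be a finite $p$-local spectrum, and let $c:X\to S_{(p)}$ be nonzero in mod-$p$ homology. Then the image of $\pi_*(c)$ is contained in no finitely generated proper ideal of $\pi_*S_{(p)}$.
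\end{maintheorem}

Ideals and modules are graded throughout. For the Smith--Toda complexes $V(0)$, $V(1)$ and $V(2)$ at large primes, the $\alpha$-, $\beta$- and $\gamma$-families are nonzero elements in the image of the collapse map~\cite{MRW}. Theorem~\ref{thm:top} supplies such elements for every finite complex at every prime.

If $\pi_*X$ is finitely generated over $\pi_*S$, then coning off a set of generators produces a ghost between finite spectra. Conjecture~\ref{conj:gh} would therefore force $X$ to be a wedge of spheres. Hovey~\cite{Hovey} verified this prediction for many finite torsion spectra. Theorem~\ref{thm:top} gives it in general.

\begin{maintheorem}[Infinite generation]\label{thm:fg}
Let $X$ be a finite spectrum. Then $\pi_*X$ is finitely generated as a $\pi_*S$-module if and only if $X$ is a finite wedge of spheres. The same holds $p$-locally.
\end{maintheorem}

We do not settle Conjecture~\ref{conj:gh}. Our theorems do not cover maps of positive Adams filtration, or cohomology classes of $Y$ that fail to lift to cobordism.

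\vspace{0.1in}
\noindent\textbf{Convention.} From now on, spectra are $p$-local unless we say otherwise, $n\geq1$, and $E=E(n)$. A \emph{type $n$ complex} is a finite spectrum that is $K(i)$-acyclic for $i<n$. We write $M_n$ for the fiber of $L_n\to L_{n-1}$. If $U$ is a type $n$ complex and $g:U\to Y$ is a map, then $U\to L_nY$ has a unique lift $\widetilde g:U\to M_nY$.
\vspace{0.1in}

The following theorem takes the place of the chromatic splitting conjecture in our argument.

\begin{maintheorem}[Detection in almost all degrees]\label{thm:detect}
Let $g:U\to Y$ be a map from a type $n$ complex to a finite spectrum. For all $t$ outside a subset of $\Z$ of density zero, and all $z\in\pi_tU$,
\[
 \widetilde gz\neq0\ \text{ in }\pi_tM_nY\quad\Longrightarrow\quad gz\neq0\ \text{ in }\pi_tL_{K(n)}Y.
\]
\end{maintheorem}

\subsection*{Constructions and detections}
Like Devinatz and Hopkins, we use a $v_n$-self map to move a monochromatic class into the homotopy of a finite spectrum. We need different arguments to construct that class and to detect the result.

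\vspace{0.2cm}
\noindent\textbf{(1) Homotopy classes from homology classes.}
Put $K_n=\Sigma^\infty K(\Z/p,n)$. For large $n$, a class in $H_0(X;\F_p)$ is represented in $\pi_n(X\wedge K_n)$. Ravenel and Wilson~\cite{RW} showed, in their proof of the Conner--Floyd conjecture, that the bottom cell of $K_n$ is nonzero in $E$-homology. By the work of Carmeli--Schlank--Yanovski~\cite{CSY22,CSY24}, the spectrum $K_n$ is $T(i)$-acyclic for $i<n$ and is small $T(n)$-locally. We identify its $T(n)$-localization in terms of $p$-adic spheres. This yields maps from skeleta of $K_n$ to spheres, and hence a periodic family in $\pi_*X$, without the telescope conjecture.

\vspace{0.2cm}
\noindent\textbf{(2) A bound on cohomology.}
We show that $\Ext^{r,t}_{E_*E}(E_*,E_*/J)$ has dimension at most a power of $\log N$ when $J=(p,v_1^{a_1},\ldots,v_{n-1}^{a_{n-1}})$ has exponents at most $N$. The proof filters by Frobenius kernels, a method familiar from generic cohomology~\cite{CPSK}.

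\vspace{0.2cm}
\noindent\textbf{(3) Counting long towers.}
If a monochromatic class dies $K(n)$-locally, then it is accounted for by a long $v_i$-tower with $i<n$. For $i>0$, the bound in (2) leaves room for few such towers. For $i=0$ we use the central automorphisms of a formal group, as in Burklund's torsion bound~\cite{Burklund}. These are the automorphisms from which Ma--Xu~\cite{MX} construct their algebraic ghosts.

\subsection*{Organization}
Section~\ref{sec:main} deduces Theorems~\ref{thm:ghost}--\ref{thm:fg} from Theorem~\ref{thm:detect} and an existence statement, Proposition~\ref{prop:exist}. Section~\ref{sec:split} proves that proposition. Section~\ref{sec:growth} establishes the bound on cohomology, and Section~\ref{sec:detect} uses it to prove Theorem~\ref{thm:detect}.

\section{Periodic families from homology classes}\label{sec:main}

A \emph{$v_i^e$-self map} of a dualizable spectrum $V$ is a self map whose Hurewicz image in $E_*(V\wedge DV)$ is $v_i^e\cdot1$, where $v_0=p$. It induces multiplication by $v_i^e$ on $E_*(V\wedge Y)$ for every $Y$. Each type $n$ complex has a $v_n^{p^k}$-self map for all large $k$. Two such self maps of the same degree commute with any given map after both are raised to a large power of $p$; see~\cite{HS} and~\cite[Section~4]{HSt}.

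Put $I_n=(p,v_1,\ldots,v_{n-1})$. Recall from~\cite{Rav92,HSt} that $M_nY=Y\wedge M_nS$ and
\[
 E_*M_nS=\Sigma^{-n}E_*/I_n^\infty,\qquad E_*/I_n^\infty=E_*/(p^\infty,v_1^\infty,\ldots,v_{n-1}^\infty).
\]
We abbreviate $\Ext_{E_*E}(E_*,M)$ to $\Ext(M)$, and similarly for $BP_*BP$-comodules.

\subsection{The construction}
The following proposition is proved in Section~\ref{sec:split}.

\begin{proposition}\label{prop:exist}
Let $W\subset K_n$ be a finite subcomplex containing the bottom cell $\iota:S^n\to W$. There are a type $n$ complex $U$, an integer $t$ divisible by $2p$, and maps
\[
 W\xrightarrow{\alpha}U\xrightarrow{h}S^{-t}
\]
such that the Hurewicz image $\theta\in E_{n+t}M_nS$ of $\widetilde h\alpha\iota$ is nonzero.
\end{proposition}

Let $X$ be finite and let $z\in H_0(X;\F_p)$. Since $H\F_p=\colim\Sigma^{-n}K_n$, for every large $n$ we can represent $z$ in $\pi_n(X\wedge W)$, where $W$ is a finite skeleton of $K_n$ of dimension greater than $n$. Apply Proposition~\ref{prop:exist}, and choose a $v_n^{p^k}$-self map $v$ of $U$ with $k\geq1$. Its degree $d$ is divisible by $2p$. For $s\geq0$, define
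\begin{equation}\label{eq:family}
 x_s=(X\wedge hv^s\alpha)z\in\pi_{n+t+sd}X,\qquad
 \widetilde x_s=(X\wedge\widetilde hv^s\alpha)z\in\pi_{n+t+sd}M_nX.
\end{equation}
Put $\theta_s=v_n^{sp^k}\theta$. This is nonzero, since $v_n$ is a unit in $E_*$.

\begin{lemma}\label{lem:family}
\leavevmode
\begin{enumerate}
\item For $c\in BP^0(X)$, the induced map $\pi_*M_nX\to E_*M_nS$ sends $\widetilde x_s$ to $\langle c,z\rangle\theta_s$, where $\langle c,z\rangle\in\F_p$ is the value on $z$ of the mod-$p$ reduction of $c$.
\item Let $f:X\to Y$ be a map to a finite spectrum. If $(M_nf)\widetilde x_s\neq0$ for all $s$, then $fx_s\neq0$ for a set of $s$ of density one.
\end{enumerate}
\end{lemma}
\begin{proof}
By the Hurewicz theorem, $BP_n(W)\cong H_n(W;\F_p)$ is generated by $\iota$. Hence $(c\wedge W)z=\langle c,z\rangle\iota$, and applying $\widetilde hv^s\alpha$ gives (1). For (2), apply Theorem~\ref{thm:detect} to $f\wedge h:\Sigma^tX\wedge U\to Y$ and the classes $(X\wedge v^s\alpha)z$, whose degrees form an arithmetic progression.
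\end{proof}

We also need a form of the torsion bound in~\cite[Section~2]{Burklund}.

\begin{lemma}\label{lem:center}
Let $M=E_*/I_n^\infty$, or let $M=E_*/J$ for an invariant ideal $J$ containing a power of $I_n$. For every integer $k$ prime to $p$, the group $\Ext^{r,2w}(M)$ is annihilated by $k^w-1$.
\end{lemma}
\begin{proof}
Morava's change of rings identifies this group with $H^r(\G;((E_n)_*\otimes_{E_*}M)_{2w})$, where $E_n$ is Morava $E$-theory and $\G$ is the extended stabilizer group. The central element $k\in\G$ acts on the coefficients by the scalar $k^{\pm w}$, and a central element acts trivially on cohomology.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:ghost}--\ref{thm:fg}}

\begin{proof}[Proof of Theorem~\ref{thm:ghost}]
We may localize at $p$. Suppose that $c\in BP^*(Y)$ pulls back to a nonzero class in $H^*(X;\F_p)$. After suspending, $c$ has degree zero, and there is $z\in H_0(X;\F_p)$ with $\langle f^*c,z\rangle=1$. Form the family~\eqref{eq:family}. By Lemma~\ref{lem:family}(1), the class $c$ sends $(M_nf)\widetilde x_s$ to $\theta_s\neq0$. Lemma~\ref{lem:family}(2) shows that $f$ is not a ghost. This proves (1).

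If $Y$ has torsion-free homology, then the Atiyah--Hirzebruch spectral sequence for $BP^*(Y)$ collapses. Thus $BP^*(Y)\to H^*(Y;\F_p)$ is onto, and (2) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:top}]
Every finitely generated proper ideal is contained in an ideal $\mathfrak a=(p,r_1,\ldots,r_m)$ with $|r_i|>0$. Let $f:S\to Y$ be the map to the cofiber of
\[
 (p,r_1,\ldots,r_m):S\vee S^{|r_1|}\vee\cdots\vee S^{|r_m|}\longrightarrow S.
\]
Since $f$ annihilates $\mathfrak a$, it is enough to show that $fc$ is not a ghost. Choose $z\in H_0(X;\F_p)$ with $c_*z=1$, and form~\eqref{eq:family} with $n$ prime to $p$. The class $y_s=(M_nc)\widetilde x_s\in\pi_*M_nS$ has Hurewicz image $\theta_s$.

Suppose that $(M_nf)y_s=0$. Then $y_s=py+\sum r_iy'_i$ with $y,y'_i\in\pi_*M_nS$. The $r_i$ act by zero on $E$-homology, so $\theta_s$ is $p$ times the Hurewicz image of $y$. That image lies in $\Ext^{0,2w}(E_*/I_n^\infty)$, where
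\[
 w=n+(t+sd)/2\equiv n\not\equiv0\pmod p.
\]
The number $(1+p)^w-1$ is $p$ times a unit, also when $p=2$. Lemma~\ref{lem:center} gives $\theta_s=0$, a contradiction. Hence $(M_nf)y_s\neq0$ for all $s$, and Lemma~\ref{lem:family}(2) applies to $fc$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fg}]
Let $X$ be a nonzero finite $p$-local spectrum with $\pi_*X$ finitely generated. Collapsing a minimal cell structure onto a top cell gives a map $c:X\to S^k$ that is nonzero in mod-$p$ homology. The image of $\pi_*(c)$ is a finitely generated ideal, so it is the unit ideal by Theorem~\ref{thm:top}. Thus $c$ has a section, and $X\simeq S^k\vee X'$. Induction on the dimension of $H_*(X;\F_p)$ shows that $X$ is a wedge of spheres.

In the integral case, this applies to $X_{(p)}$ for every $p$. It follows that $H_*(X;\Z)$ is free and that the Hurewicz map is onto. Lifting a basis gives an equivalence from a wedge of spheres to $X$. The converse is clear.
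\end{proof}

\section{A telescopic splitting}\label{sec:split}

This section proves Proposition~\ref{prop:exist}. Put $\ell=p-1$, write $S_{T(n)}$ for the $T(n)$-local sphere, and consider the commutative algebra $A=L_{T(n)}\Sigma^\infty_+K(\Z/p,n)$. We use the following results.
\begin{enumerate}
\item[(a)] The spectrum $K_n$ is $T(i)$-acyclic for $0\leq i<n$, and $A$ is dualizable among $T(n)$-local spectra~\cite{CSY22}. For $p=2$, we have $A\simeq S_{T(n)}\times S_{T(n)}$~\cite{CSY24}.
\item[(b)] The class of the bottom cell in $BP_nK_n$ has annihilator $I_n$; see~\cite[Section~10]{RW}, and the appendix of~\cite{JW} for $p=2$. By Landweber exactness, it is nonzero in $E_*K_n$.
\item[(c)] For odd $p$, we have $K(n)_*A=K(n)_*[a]/(a^p-\varepsilon v_na)$, where $\varepsilon=\pm1$ and $|a|=|v_n|/\ell$~\cite{RW}.
\item[(d)] A $T(n)$-local ring spectrum with trivial $K(n)$-homology is zero, by the nilpotence theorem~\cite{HS,CSY22}. Applied to endomorphism rings, this shows that $K(n)_*$ detects equivalences between dualizable objects.
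\end{enumerate}
Until Subsection~\ref{subsec:exist}, smash products and colimits are $T(n)$-local unless indicated.

\subsection{A $p$-adic sphere}
The next construction imitates the $K(n)$-local $p$-adic spheres of~\cite{HMS}. Telescopic versions have also been constructed by Keidar~\cite{Keidar}.

In the category of spectra, write the fiber of the finite localization $S\to L_{n-1}^fS$ as the colimit of type $n$ complexes $U_1\xrightarrow{g_1}U_2\xrightarrow{g_2}\cdots$. Choose $v_n^{p^{k_i}}$-self maps $w_i$ of $U_i$, with $1\leq k_1<k_2<\cdots$, such that
\[
 w_{i+1}g_i=g_iw_i^{p^{k_{i+1}-k_i}},\qquad w_i\wedge1=1\wedge w_i\ \text{ on }U_i\wedge U_i.
\]
Put $t_i=|w_i|/\ell$ and $m_i=(p^{k_{i+1}-k_i}-1)/\ell$. Then $2p$ divides $t_i$, and $t_{i+1}=t_i+m_i|w_i|$. Since $w_i$ is a $T(n)$-local equivalence, we can define
\begin{equation}\label{eq:Z}
 Z=\colim\bigl(\cdots\longrightarrow\Sigma^{t_i}U_i\xrightarrow{g_iw_i^{-m_i}}\Sigma^{t_{i+1}}U_{i+1}\longrightarrow\cdots\bigr).
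\end{equation}
The equivalences $w_i\wedge1\wedge\cdots\wedge1:\Sigma^{\ell t_i}U_i^{\wedge\ell}\to U_i^{\wedge\ell}$ carry the transition maps for $Z^{\wedge\ell}$ to the maps $g_i^{\wedge\ell}$. Therefore $Z^{\wedge\ell}\simeq S_{T(n)}$. Moreover, $K(n)_*Z$ is free of rank one on a class of degree $|v_n|/\ell$.

\begin{proposition}\label{prop:split}
The spectrum $A$ is a retract of a finite wedge of spectra $Z^{\wedge j}$ with $1\leq j\leq\ell$.
\end{proposition}

For $p=2$ this is (a). At odd primes we need to lift idempotents from $K(n)$-homology.

\subsection{Lifting idempotents}
Assume that $p$ is odd, so that $K(n)_*$ is a symmetric monoidal functor. A general comparison of $T(n)$-local and $K(n)$-local Galois theory has been announced by Burklund, Clausen and Levy. We prove the case we need directly, using Jeff Smith's idempotents~\cite[Appendix~C]{Rav92}. A vector space over an evenly graded field has dimension $(a|b)$ if its even and odd parts have dimensions $a$ and $b$.

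\begin{lemma}[Smith]\label{lem:smith}
Given $a,b\geq0$, there are an integer $k\geq1$ and an idempotent in $\Z_{(p)}[\Sigma_k]$ that is zero on the $k$th tensor power of a space of dimension $(a|b)$ in characteristic $p$, and nonzero on that of a space of dimension $(a+1|b+1)$.
\end{lemma}
\begin{proof}
Let $m=a+1+\lfloor b/\ell\rfloor$ and $\lambda=(\ell m,\ell(m-1),\ldots,\ell)$. All hook lengths of $\lambda$ are prime to $p$, so the Young idempotent of $\lambda$ is $p$-integral. Its rank on a tensor power can therefore be computed in characteristic zero. There it is nonzero in dimension $(a'|b')$ exactly when $\lambda_{a'+1}\leq b'$~\cite{BR}. We have $\lambda_{a+1}>b\geq\lambda_{a+2}$.
\end{proof}

\begin{lemma}\label{lem:idempotent}
Let $B$ be a $T(n)$-local commutative algebra such that $K(n)_*B$ is finite over $K(n)_*$ and is a product of evenly graded fields. Let $e\in K(n)_0B$ be an idempotent that is primitive for the coaction of $K(n)_*K(n)$. Then $B\simeq B_1\times B_2$ with $K(n)_*B_1=eK(n)_*B$.
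\end{lemma}
\begin{proof}
For a $B$-module $C$, the module $K(n)_*C$ is a product of vector spaces, one over each field factor. By the K\"unneth spectral sequence, each of these spaces is a symmetric monoidal functor of $C$. The \emph{support} of $C$ is the set of factors at which the space is nonzero.

For a large finite subcomplex $Y\subset K(n)$, represent $e$ by a map $\phi:DY\to B$. As $Y$ grows, the images of $\phi_*:K(n)^*Y\to K(n)_*B$ decrease, so they stabilize. All the groups $K(n)^iY$ are finite. Hence the stable image is the image of $\varprojlim K(n)^*Y=K(n)^*K(n)$, which is $K(n)_*\cdot e$ because $e$ is primitive. Fix $Y$ with this image.

The map $B\wedge DY\to B$ is onto at the factors where $e=1$, and zero at the others. Its cofiber $C$ therefore has some dimension $(a|b)$ at the former, and dimension $(a+1|b+1)$ at the latter. Lemma~\ref{lem:smith} gives a summand $C_1$ of a tensor power of $C$ whose support is $\{e=0\}$. Using $1-e$, we obtain in the same way a module $C_2$ whose support is $\{e=1\}$. Both are dualizable, so $C_1\otimes_BC_2=0$ by (d).

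Let $B\to B_i$ be the smashing localization away from $C_i$. Explicitly, if $F$ is the fiber of $B\to C_i\otimes_BDC_i$, then $B_i=\colim_k(DF)^{\otimes k}$. We have $B_i\otimes_BC_i=0$, and the fiber of $B\to B_i$ lies in the localizing ideal generated by $C_i$. The tensor product of the two fibers is thus zero, so $B$ is the pullback of $B_1$ and $B_2$ over $B_1\otimes_BB_2$. The support of $B_i$ is disjoint from that of $C_i$. It follows that the ring $B_1\otimes_BB_2$ has empty support, and it is zero by (d).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:split}]
Let $p$ be odd. The symmetry of $Z\wedge Z$ is multiplication by an element $\sigma\in\pi_0S_{T(n)}$ with $\sigma^2=1$. The idempotent $(1-\sigma)/2$ is zero in $K(n)$-homology, because $K(n)_*Z$ is even. Hence $\sigma=1$ by (d).

Any equivalence $Z^{\wedge\ell}\simeq S_{T(n)}$ therefore defines a symmetric monoidal functor from $\Z/\ell$ to the Picard groupoid of the homotopy category. The higher homotopy groups of the Picard spectrum are $p$-local, so this lifts to a map from $H\Z/\ell$ to the Picard spectrum. Its colimit is a commutative algebra
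\[
 R\simeq\bigvee_{j=1}^{\ell}Z^{\wedge j},\qquad K(n)_*R=K(n)_*[x]/(x^\ell-\mu v_n),\qquad\mu\in\F_p^\times.
\]
Rescaling the chosen equivalence by an integer, we arrange that $\mu=\varepsilon$. Put $B=A\wedge R$. By (c),
\[
 K(n)_*B=\F_p[x^{\pm1}][a]/(a^p-x^{p-1}a)
\]
is a product of $p$ copies of the graded field $K(n)_*R$.

We claim that its idempotents are primitive. Extend scalars to $\overline\F_p$ and set $v_n=1$. Modulo nilpotents, $K(n)_*K(n)$ becomes the ring of continuous functions on the strict stabilizer group~\cite[Section~6.2]{Rav86}, which is a pro-$p$ group. It acts on the $p-1$ geometric points of $K(n)_*R$, and on the $p-1$ points of $K(n)_*A$ other than the augmentation. Both actions must be trivial. Thus for each idempotent $e$ of $K(n)_*B$, the commuting idempotents $\psi(e)$ and $1\otimes e$ agree modulo nilpotents, and so they are equal.

Lemma~\ref{lem:idempotent} now gives $p$ dualizable factors $B_\lambda$ of $B$. The maps $B\to\prod_\lambda B_\lambda$ and $R\to B_\lambda$ are $K(n)$-equivalences, hence equivalences by (d). Since $A$ is a retract of $A\wedge R$, the proposition follows.
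\end{proof}

\subsection{Proof of Proposition~\ref{prop:exist}}\label{subsec:exist}
By (a), $K_n$ is $L_{n-1}^f$-acyclic, so $K_n\simeq\colim_iU_i\wedge K_n$ as a spectrum. Hence $W\to K_n$ factors through a map $\alpha:W\to U$ to a type $n$ complex. We also have $L_nK_n\simeq M_nK_n$, and $M_n$ inverts $T(n)$-equivalences. By (b) and Proposition~\ref{prop:split}, there is a map $U\to Z^{\wedge j}$, with $j\geq1$, under which $\alpha\iota$ has nonzero image in $E_*M_n(Z^{\wedge j})$.

Since $U$ is $T(n)$-locally compact, this map factors through $\Sigma^{jt_i}L_{T(n)}U_i^{\wedge j}$ for some $i$. Compare the colimits
\[
 E_*M_n(Z^{\wedge j})=\colim_i\Sigma^{jt_i}E_*(U_i^{\wedge j}),\qquad E_*M_nS=\colim_iE_*(U_i^{\wedge j}).
\]
By~\eqref{eq:Z}, their transition maps differ by powers of the unit $v_n$. An element of $E_*(U_i^{\wedge j})$ is therefore nonzero in one colimit exactly when it is nonzero in the other. Composing with $U_i^{\wedge j}\to S$, we obtain a map $U\to\Sigma^{jt_i}S_{T(n)}$ under which $\alpha\iota$ has nonzero image in $E_*M_nS$.

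Finally, $[U,S_{T(n)}]_*=v^{-1}[U,S]_*$ for a $v_n^{p^k}$-self map $v$ of $U$ with $k\geq1$. After precomposition with a power of $v$, our map lifts to a map $h:U\to S^{-t}$. This multiplies the class in $E_*M_nS$ by a unit, and $t$ is divisible by $2p$. \qed

\section{A polylogarithmic bound}\label{sec:growth}

The goal of this section is the following estimate.

\begin{theorem}\label{thm:growth}
Fix $p$, $n$ and $r\geq0$. Let $a_1\leq\cdots\leq a_{n-1}\leq N$ be powers of $p$, and put $J=(p,v_1^{a_1},\ldots,v_{n-1}^{a_{n-1}})$. Then, uniformly in $t$ and the $a_i$,
\[
 \dim\Ext^{r,t}(E_*/J)=O\bigl((\log N)^{2(r+n-1)}\bigr)\qquad(N\to\infty).
\]
\end{theorem}

Each initial segment of the generators of $J$ is invariant, and $v_n^N$ is invariant modulo $J$. The theorem follows from two propositions, proved in Subsections~\ref{subsec:frob} and~\ref{subsec:denominators}.

\begin{proposition}\label{prop:connective}
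For fixed $r$, we have $\dim\Ext^{r,t}(BP_*/p)=O((\log t)^{2r})$.
\end{proposition}

\begin{proposition}\label{prop:onto}
There is a constant $C=C(p,n,r)$ such that $\Ext^{r,t}(BP_*/J)\to\Ext^{r,t}(E_*/J)$ is onto for $t\geq CN^{n^2}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Multiplying by a power of $v_n^N$, we may assume that $t\geq CN^{n^2}$ and $t=O(N^{n^2})$. It then suffices to bound $\Ext^{r,t}(BP_*/J)$. The long exact sequences for $v_1^{a_1},\ldots,v_{n-1}^{a_{n-1}}$ bound its dimension by a sum of $2^{n-1}$ terms $\dim\Ext^{r',t'}(BP_*/p)$, with $r'\leq r+n-1$ and $t'\leq t$. Now apply Proposition~\ref{prop:connective}.
\end{proof}

\subsection{Frobenius kernels}\label{subsec:frob}
We use the algebraic Novikov filtration~\cite[Section~4.4]{Rav86}. Define a Hopf algebra $P=\F_p[t_1,t_2,\ldots]$ and a comodule algebra $Q=\F_p[q_0,q_1,\ldots]$ by
\[
 \Delta t_k=\sum_it_i\otimes t_{k-i}^{p^i},\qquad\psi q_k=\sum_iq_i\otimes t_{k-i}^{p^i}\qquad(t_0=1).
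\]
Give $t_k$ the bidegree $(w,u)=(p^k-1,0)$, and give $q_k$ the bidegree $(p^k-1,1)$. We call $w$ the weight. Write $q=q_0$ and $H^r(M)=\Ext^r_P(\F_p,M)$. When the cobar complex of $BP_*/p$ is filtered by powers of $(v_1,v_2,\ldots)$, its associated graded is the cobar complex of $Q/q$. Hence
\begin{equation}\label{eq:novikov}
 \dim\Ext^{r,2w}(BP_*/p)\leq\sum_u\dim H^r(Q/q)_{w,u}.
\end{equation}

Let $P_L$ and $Q_L$ be generated by the variables of index at most $L$. A superscript $(k)$ denotes the subalgebra of $p^k$th powers.

\begin{lemma}\label{lem:kernel}
Put $\overline P=P_L/(t_1^{p^k},\ldots,t_L^{p^k})$. Then
\[
 H^0(\overline P;Q_L)=\bigoplus_{0\leq j<p^k}q^jQ_L^{(k)},\qquad q^{Lp^k}H^b(\overline P;Q_L)=0\quad(b>0).
\]
\end{lemma}
\begin{proof}
The map $q_j\mapsto qt_j$ embeds $Q_L$ in $\F_p[q]\otimes P_L$ as a comodule algebra. The $\overline P$-primitives of $P_L$ are $P_L^{(k)}$, which gives the first formula.

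Let $\Lambda\in\overline P^*$ be dual to the top monomial $\prod_jt_j^{p^k-1}$. The augmentation ideal of $\overline P^*$ annihilates $\Lambda$. For $x=\prod_{j=1}^Lq_j^{p^k-1}$, the element $\Lambda x$ has weight zero, and the coaction formula gives $\Lambda x=q^{L(p^k-1)}$. Multiplication by this element is the composite of the $\overline P^*$-linear maps
\[
 Q_L\xrightarrow{y\mapsto\Lambda\otimes y}\overline P^*\otimes Q_L\xrightarrow{\beta\otimes y\mapsto(\beta x)y}Q_L.
\]
The middle module, with the diagonal action, is free and hence injective.
\end{proof}

In particular, $H^0(Q)=\F_p[q]$. For a bigraded vector space $M$ and $i\geq0$, put
\[
 \dim_{i,m}M=\sum_{p^iw+(p^i-1)u=m}\dim M_{w,u},\qquad\|M\|_{i,T}=\max_{m\leq T}\dim_{i,m}M.
\]

\begin{lemma}\label{lem:recursion}
Let $T\geq1$, and let $L$ be the least integer with $p^L>T$.
\begin{enumerate}
\item For $i,r\geq0$, we have $\|H^r(Q/q)\|_{i,T}\leq\sum_{b=0}^rL^b\,\|H^{r-b}(Q)\|_{i+1,T}$.
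\item For $i,r\geq1$, we have $\|H^r(Q)\|_{i,T}\leq prL(L+1)\,\|H^{r-1}(Q/q)\|_{i,T'}$, where $T'=T+2p^{i+1}rL$.
\end{enumerate}
\end{lemma}
\begin{proof}
Only weights at most $T$ contribute to the left sides. In these weights we may replace $(P,Q)$ by $(P_L,Q_L)$.

(1) The assignments $t_k\mapsto t_k^p$ and $q_k\mapsto q_{k+1}$ identify $(P,Q)$ with $(P^{(1)},Q/q)$. They send bidegree $(w,u)$ to $(pw+(p-1)u,u)$, and so turn $\dim_{i+1,m}$ into $\dim_{i,m}$. Let $\overline P=P/(t_1^p,t_2^p,\ldots)$. It coacts trivially on $Q/q$, and we have a Cartan--Eilenberg spectral sequence
\[
 H^a\bigl(P^{(1)};H^b(\overline P;\F_p)\otimes Q/q\bigr)\Longrightarrow H^{a+b}(Q/q).
\]
The generators of $\overline P$ are primitive. The part of $H^b(\overline P;\F_p)$ of weight at most $T$ therefore has dimension at most $\binom{L+b-1}{b}\leq L^b$. Filtering it by weight gives trivial comodules, and (1) follows.

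(2) Let $H$ be the part of $H^r(Q)$ of weight at most $T$, and write $H[q^e]$ for the kernel of $q^e$. Put $e_k=rLp^k$. Consider the Cartan--Eilenberg spectral sequence of $P_L^{(k)}\subset P_L$ with coefficients in $Q_L$. It is $\F_p[q]$-linear. By Lemma~\ref{lem:kernel}, its edge map in weights at most $T$ has the form
\[
 \phi_k:H_k\longrightarrow H,\qquad H_k\subset\bigoplus_{0\leq j<p^k}q^j\,\Phi^kH.
\]
Here $\Phi^k$ multiplies bidegrees by $p^k$, and $q^{p^k}\Phi^kx=\Phi^k(qx)$. The kernel and cokernel of $\phi_k$ are each built from at most $r$ subquotients of positive rows. Both are thus annihilated by $q^{e_k}$. Since $r>0$, the group $H$ vanishes in weight zero. It follows that $H_L=0$ and $H=H[q^{e_L}]$.

Let $\mu=\|H^{r-1}(Q/q)\|_{i,T'}$. The connecting map takes $H^{r-1}(Q/q)_{w,u+1}$ onto $H[q]_{w,u}$. Filtering $H[q^{e_1}]$ by the kernels of the powers of $q$, we obtain
\begin{equation}\label{eq:short}
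 \dim_{i,m}H[q^{e_1}]\leq e_1\mu\qquad(m\leq T+p^ie_0).
\end{equation}
For $0\leq k<L$, multiplication by $q^{e_k}$ embeds $H[q^{e_{k+1}}]/H[q^{e_k}]$ in
\[
 \operatorname{im}(\phi_k)\cap H[q^{e_{k+1}-e_k}]\subset\phi_k\bigl(H_k[q^{e_{k+1}}]\bigr),
\]
and $H_k[q^{e_{k+1}}]\subset\bigoplus_jq^j\Phi^k(H[q^{e_1}])$. Thus $\dim_{i,m}$ of this quotient is at most the sum of $\dim_{i,m'}H[q^{e_1}]$ over the solutions of
\[
 p^km'+(p^i-1)j=m+(p^i-1)e_k,\qquad0\leq j<p^k.
\]
Since $p^i-1$ is prime to $p$, there is exactly one solution. If $m\leq T$, then $m'\leq T+p^ie_0$. By~\eqref{eq:short}, each of the $L+1$ quotients of $0\subset H[q^{e_0}]\subset\cdots\subset H[q^{e_L}]=H$ contributes at most $e_1\mu$ to $\dim_{i,m}H$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:connective}]
We have $\|H^0(Q)\|_{i,T}=1$ for $i\geq1$. Lemma~\ref{lem:recursion} and induction on $r$ show that $\|H^r(Q)\|_{i,T}$ for each $i\geq1$, and $\|H^r(Q/q)\|_{i,T}$ for each $i\geq0$, are $O((\log T)^{2r})$. Take $i=0$ and use~\eqref{eq:novikov}.
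\end{proof}

\subsection{Clearing denominators}\label{subsec:denominators}
In this subsection, put $A=v_n^{-1}BP_*/J$ and
\[
 B=(E_n)_*/J=\F_{p^n}[v_1,\ldots,v_{n-1}][u^{\pm1}]/(v_1^{a_1},\ldots,v_{n-1}^{a_{n-1}}).
\]
The map $A\to B$ sends $v_n$ to $u^{1-p^n}$, and sends $v_i$ to zero for $i>n$. Let $\Omega_A$ and $\Omega_B$ be the cobar complexes of the Hopf algebroids induced from $BP_*BP$. By Morava's theorem~\cite{HSa,DH}, both compute $\Ext(E_*/J)$, and $\Omega_B$ is the complex of continuous cochains on $\G$ with values in $B$.

Define the \emph{defect} of a monomial by
\[
 \delta(v_i)=p^i-p^n,\qquad\delta(t_i)=p^i-1,\qquad\delta(u)=0,
\]
and let $F_D$ denote the span of the monomials of defect at most $D$. A monomial of $\Omega_A$ of degree $2w$, whose exponents in the $v_i$ have sum $m$, has defect $w-(p^n-1)m$. The structure maps do not decrease $m$, so $F_D\Omega_A$ and $F_D\Omega_B$ are subcomplexes.

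\begin{lemma}\label{lem:filtered}
For every $D$, the map $F_D\Omega_A\to F_D\Omega_B$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
Form the Rees algebras $A'=\bigoplus_DF_DA\cdot\epsilon^D$ and $B'=\bigoplus_DF_DB\cdot\epsilon^D$. They are bigraded by internal degree and $D$. The Rees construction of $A\otimes_{BP_*}BP_*BP$ is a flat Hopf algebroid $\Gamma'=A'[t_1,t_2,\ldots]$, where we keep the names of the generators. The algebra $B'$ is finite free over $B_0=A'/(v_{n+1},v_{n+2},\ldots)$.

We claim that $B_0[t_1,t_2,\ldots]$ is free over $A'$, via $\eta_R$, on the monomials in the $t_i$ with exponents less than $p^n$. Modulo the invariant ideal $(\epsilon,v_1,\ldots,v_{n-1})$, we have $\eta_R(v_n)=v_n$ and $\eta_R(v_{n+i})=v_nt_i^{p^n}$, so these monomials form a basis there. The elements $v_1,\ldots,v_{n-1}$ are nilpotent, and the $D$-grading is bounded below. By Nakayama's lemma, the monomials generate. The free module on them has the same finite dimension as $B_0[t_1,t_2,\ldots]$ in each bidegree, because $v_{n+i}$ and $v_nt_i^{p^n}$ have the same bidegree. This proves the claim.

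Hence $\eta_R:A'\to B'\otimes_{A'}\Gamma'$ is faithfully flat. By the faithfully flat change-of-rings theorem~\cite[Theorem~3.3]{HSa}, the map of cobar complexes $\Omega_{A'}\to\Omega_{B'}$ is a quasi-isomorphism. Flatness also shows that $\Omega_{B'}$ has no $\epsilon$-torsion. Its part of degree $D$ therefore embeds in $\Omega_B$ with image $F_D\Omega_B$, and the same holds for $A$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:onto}]
Let $\mathcal O$ be the endomorphism ring of the Honda formal group, and put $G_j=1+p^j\mathcal O$ for $j\geq2$. These are uniform pro-$p$ groups, normal in $\G$. The group $G_{j+1}$ consists of the $p$th powers in $G_j$, and $H^*(G_j;\F_p)$ is generated in degree one~\cite{Lazard}. Restriction from $G_j$ to $G_{j+1}$ is therefore zero on positive-degree cohomology with trivial $\F_p$-coefficients.

The space $B_t$ has dimension at most $nN^{n-1}$ over $\F_p$. Let $b$ be least with $p^b\geq nN^{n-1}$. Since $G_2$ acts unipotently on $B_t$, the subgroup $G_{b+2}$ acts trivially. For $j\geq b+2$, the map from the Hochschild--Serre spectral sequence of $G_j\subset\G$ to that of $G_{j+1}\subset\G$ vanishes on positive rows. Thus the filtration of a class in $H^r(\G;B_t)$ increases at each step until it reaches $r$. Every class is consequently inflated from $\G/G_j$, where $j=b+2+r$.

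Such a class is represented by a $B$-linear combination of cochains $\phi_1(g_1)\cdots\phi_r(g_r)$, with $\phi_i:\G/G_j\to\F_p$. Modulo $I_n$, the functions on $\G/G_j$ are spanned, over the two copies of $\F_{p^n}[u^{\pm1}]$, by the monomials in $t_1,\ldots,t_{nj-1}$ with exponents less than $p^n$~\cite[Section~6.2]{Rav86}. These have defect at most $p^{n+nj}$. Choose $\phi_i'\in F_{p^{n+nj}}\Omega_B^1$ congruent to $\phi_i$ modulo $I_n$. Since $p=v_1^N=\cdots=v_{n-1}^N=0$ in $B$, we have $(\phi_i')^N=\phi_i^N=\phi_i$. Also $B=F_0B$. Our class thus has a representative in $F_D\Omega_B$, where
\[
 D=rNp^{n+nj}=O(N^{n^2}).
\]
By Lemma~\ref{lem:filtered}, it has one in $F_D\Omega_A$.

Write a monomial of degree $2w$ in $F_D\Omega_A$ as $v_n^em_-m_+$, where $m_-$ collects the variables $v_1,\ldots,v_{n-1}$. Both $|m_-|/2$ and $-\delta(m_-)$ are at most $nNp^n$. Moreover,
\[
 |m_+|/2\leq2\delta(m_+)\leq2(D+nNp^n).
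\]
Hence $e\geq0$ whenever $w\geq2D+3nNp^n$. In that range the representative lies in the cobar complex of $BP_*/J$, which is a subcomplex of $\Omega_A$.
\end{proof}

\section{Detection in almost all degrees}\label{sec:detect}

We now work $E$-locally and prove Theorem~\ref{thm:detect}. Let $\overline E$ be the fiber of $L_nS\to E$. By the theorem of Hopkins and Ravenel, there is an integer $\kappa$ such that $\overline E^{\wedge\kappa}\to L_nS$ is null; see~\cite[Chapter~8]{Rav92} and~\cite[Section~5]{HSa}. This has two consequences. Every $E$-based Adams spectral sequence converges, with $E_{\kappa+1}=E_\infty$ concentrated in filtrations less than $\kappa$. Also, a self map of a dualizable $V$ with zero Hurewicz image in $E_*(V\wedge DV)$ lifts to $\overline E\wedge V$, so its $\kappa$th power is null.

\subsection{Moore objects of controlled size}

\begin{definition}
A \emph{Moore object of type $i$} is a suspension of a spectrum $V_i$ obtained as follows. We have $V_0=L_nS$ and $V_1=V_0/p^{a_0}$. For $j\geq1$, the spectrum $V_{j+1}$ is the cofiber of a $v_j^{a_j}$-self map of $V_j$, where $a_1\leq a_2\leq\cdots$ are powers of $p$. Its \emph{size} is the largest of $p^{a_0},a_1,\ldots,a_{i-1}$.
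\end{definition}

For $i\leq n$, we have $E_*V_i=E_*/(p^{a_0},v_1^{a_1},\ldots,v_{i-1}^{a_{i-1}})$. From now on, $N$ denotes a large power of $p$.

\begin{lemma}\label{lem:selfmap}
Let $V$ be a Moore object of type $i<n$.
\begin{enumerate}
\item If $i\geq1$ and $V$ has size at most $N$, then it has a $v_i^e$-self map with $e=N^{2^n(\kappa+2)}$.
\item Let $w$ be any $v_i^e$-self map of $V$, and let $X$ be dualizable. If $v_i^e$ annihilates $E_*(X\wedge DX)$, then $w^\kappa\wedge X=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Taking a cofiber at most doubles the exponent of an annihilator. For $j<i\leq n$ and any $X$, it follows that
\begin{equation}\label{eq:ann}
 v_j^{2^ia_j}E_*(V_i\wedge X)=0.
\end{equation}
Put $N_1=N^{2^n}$. Then $(N_1,v_1^{N_1},\ldots,v_{i-1}^{N_1})$ annihilates the ring $E_*(V\wedge DV)$. Since $v_i$ is invariant modulo $I_i$, the element $y=v_i^{N_1^2}$ is invariant modulo this ideal. Thus $y$ is a central element of the $E_2$-term for $V\wedge DV$. This term is annihilated by $N_1$. By the Leibniz rule, the $N_1$th power of an even central element on any page survives to the next. Hence $y^{N_1^\kappa}$ is a permanent cycle, which proves (1).

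For (2), the Hurewicz image of $w\wedge X$ is $v_i^e\cdot1=0$.
\end{proof}

\begin{lemma}\label{lem:size}
Let $Y$ be finite. There is an integer $C$, depending only on $p$, $n$ and $Y$, with the following properties for every Moore object $V$ of type $n$.
\begin{enumerate}
\item If $V$ has size at most $N$, then $\pi_t(Y\wedge V)$ has length at most $(\log N)^C$ for all $t$.
\item Whatever the size of $V$, the set of $t$ with $N^C\pi_t(Y\wedge V)\neq0$ has upper density at most $C/N$.
\end{enumerate}
\end{lemma}
\begin{proof}
By induction on cells, we may take $Y=S$ and $V=V_n$. The group $\pi_tV$ is built from subquotients of $\Ext^{r,t+r}(E_*V)$ with $r<\kappa$. The comodule $E_*V$ is built from $a_0\leq\log_pN$ copies of a comodule $E_*/J$ as in Theorem~\ref{thm:growth}. That theorem gives (1). By Lemma~\ref{lem:center} with $k=1+p^2$, the group $\Ext^{r,2w}(E_*V)$ is annihilated by $p^2w$. It is thus annihilated by $N^3$ unless $N$ divides $w$, which gives (2).
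\end{proof}

\subsection{Long towers are rare}

\begin{lemma}\label{lem:towers}
Let $\Pi$ be a graded abelian group whose components have length at most $\lambda$, and let $w$ be an endomorphism of degree $d$. For $b\geq1$, the set of $t$ such that $w^{b-1}\Pi_{t+d}\neq w^b\Pi_t$ has upper density at most $\lambda/b$.
\end{lemma}
\begin{proof}
For such a $t$, we also have $w^k\Pi_{t+d}\neq w^{k+1}\Pi_t$ for all $0\leq k<b$. Thus $w^k\Pi/w^{k+1}\Pi$ is nonzero in degree $t+(k+1)d$. In each degree, these $b$ quotients have total length at most $\lambda$. The number of such $t$ with $|t|\leq T$ is therefore at most $\lambda(2T+1+b|d|)/b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:detect}]
Let $C$ be as in Lemma~\ref{lem:size}. Take $N\geq\kappa$ so large that $N,v_1^N,\ldots,v_{n-1}^N$ annihilate $E_*(U\wedge DU)$. All implied constants below are independent of $N$.

We first construct Moore objects $F_i$ of type $i$ and size $N^{O(1)}$, maps $F_n\to\cdots\to F_0=L_nS$, and compatible lifts $g_i:U\to Y\wedge F_i$ of $g$. Suppose that $F_i$ and $g_i$ are given, with $i<n$.
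\begin{itemize}
\item If $i=0$, let $w$ be multiplication by $N^\kappa$, and put $b=C+1$.
\item If $i>0$, let $w$ be the $N$th power of a self map from Lemma~\ref{lem:selfmap}(1), and put $b=N$.
\end{itemize}
Write $d$ for the degree of $w$. Define $F'$ and $F_{i+1}$ by a map of fiber sequences
\begin{equation}\label{eq:ladder}
\begin{tikzcd}[column sep=large]
 \Sigma^{-d-1}F_i\arrow[r,"\partial"]\arrow[d,"w^{b-1}"']&F'\arrow[r]\arrow[d]&F_i\arrow[r,"w"]\arrow[d,equal]&\Sigma^{-d}F_i\arrow[d,"w^{b-1}"]\\
 \Sigma^{-bd-1}F_i\arrow[r,"\partial"']&F_{i+1}\arrow[r]&F_i\arrow[r,"w^b"']&\Sigma^{-bd}F_i.
\end{tikzcd}
\end{equation}
Lemma~\ref{lem:selfmap}(2) gives $w\wedge DU=0$. Hence $g_i$ lifts to $Y\wedge F'$. Let $g_{i+1}$ be the composite of a lift with $Y\wedge F'\to Y\wedge F_{i+1}$.

Next we construct a second Moore object $V=V_n$ of size $N^{O(1)}$. By~\eqref{eq:ann} and Lemma~\ref{lem:selfmap}, each self map in its construction can be chosen to become null after smashing with $F_n$. Then the inclusion of the bottom cell gives a split monomorphism
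\begin{equation}\label{eq:split}
 F_n\longrightarrow F_n\wedge V.
\end{equation}
For $z\in\pi_tU$, let $z_i\in\pi_t(Y\wedge F_i\wedge V)$ be the image of $g_iz$.

Fix $i<n$, and put $\Pi=\pi_*(Y\wedge F_i\wedge V)$. Suppose that $z_i=0$. By the top row of~\eqref{eq:ladder}, the image of $z$ in $\pi_t(Y\wedge F'\wedge V)$ is $\partial y$ for some $y\in\Pi_{t+1+d}$. Thus $z_{i+1}=\partial(w^{b-1}y)$. This is zero provided that
\begin{equation}\label{eq:good}
 w^{b-1}\Pi_{t+1+d}=w^b\Pi_{t+1}.
\end{equation}
For $i=0$, Lemma~\ref{lem:size}(2) shows that both sides vanish outside a set of $t$ of upper density at most $C/N$. For $i>0$, the spectrum $F_i$ has $2^i$ cells, so the components of $\Pi$ have length $O((\log N)^C)$ by Lemma~\ref{lem:size}(1). Lemma~\ref{lem:towers} then applies with $b=N$. We conclude that~\eqref{eq:good} holds for every $i<n$, for all $t$ outside a set of upper density $O((\log N)^C/N)$.

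Let $t$ lie outside this set, and suppose that $gz=0$ in $\pi_tL_{K(n)}Y$. Since $V$ is dualizable and $K(i)$-acyclic for $i<n$, the spectrum $Y\wedge V$ is $K(n)$-local. Hence $z_0=0$, and therefore $z_n=0$. The splitting~\eqref{eq:split} gives $g_nz=0$. As $F_n$ is $L_{n-1}$-acyclic, the map $Y\wedge F_n\to L_nY$ lifts to $M_nY$. By uniqueness of lifts, $\widetilde g$ factors through $g_n$. Thus $\widetilde gz=0$.

The set of degrees in which the implication of the theorem fails does not depend on $N$, and has upper density $O((\log N)^C/N)$. Letting $N\to\infty$ completes the proof.
\end{proof}

\begin{remark}
The lifting hypothesis in Theorem~\ref{thm:ghost} is used only to show that $(M_nf)\widetilde x_s\neq0$. Without it, this class can have zero image in $E$-homology. This already happens when $f_*z$ is the bottom class of $Y=S/p$, because $E_*M_nS$ is $p$-divisible. To prove by this method that all ghosts between finite spectra vanish in mod-$p$ homology, one would have to detect these classes in positive filtration for a set of $s$ of positive density.
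\end{remark}

\end{document}
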